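\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cH}{\mathcal{H}^{n-1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Smooth Apparent Horizons and Black Hole Existence]{Smooth Apparent Horizons in Spacetimes of Dimension at Most Eleven and Black Hole Existence in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The existence theory for apparent horizons produces smooth hypersurfaces only in spatial dimensions $n\leq 7$, and the theorems on existence and topology of black holes inherit this restriction. We show that for $n=8,9,10$ singularities can be avoided at almost all times. More precisely, in any foliated spacetime satisfying the null energy condition, outside a set of times of Hausdorff dimension less than one, every outer trapped surface is enclosed by a smooth stable marginally outer trapped surface. Neither the spacetime nor the foliation is perturbed. For larger $n$, the bound on the dimension of the singular set improves by more than two at almost every time. We also extend the Schoen-Yau black hole existence theorem to all dimensions, with size measured by the codimension two Urysohn width.
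\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g,k)$ be an initial data set for the Einstein equations. A two-sided hypersurface $\Sigma$ has null expansion $\theta^+=H+\Tr_\Sigma k$, and is a \textit{marginally outer trapped surface} (MOTS), or apparent horizon, if $\theta^+=0$. Andersson-Metzger \cite{AM} and Eichmair \cite{E1,E2} proved that a smooth stable MOTS lies between a trapped inner barrier and an untrapped outer barrier when $n\leq 7$. In higher dimensions their method gives a surface that may have a singular set of dimension $n-8$. This is why the black hole existence theorem of Schoen-Yau \cite{SY83} was extended by Hirsch-Kazaras-Khuri-Zhang \cite{HKKZ} only up to $n=7$. It also limits the use of the Galloway-Schoen topology theorem \cite{GS}, which assumes that the horizon is smooth. The recent proofs of the spacetime positive mass theorem in all dimensions \cite{BW,HKLZ} work around the singular set and do not produce a smooth horizon.

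For area minimizing hypersurfaces, singularities can be removed by perturbing the metric or the boundary data. This is due to Hardt-Simon \cite{HS} and Smale \cite{Sm} for $n=8$, to Chodosh-Mantoulidis-Schulze \cite{CMS1,CMS2} for $n=9,10$, and to Chodosh-Mantoulidis-Schulze-Wang \cite{CMSW} for $n=11$. We know of no such result for MOTS, even when $n=8$. There are two obstacles. A MOTS minimizes no functional, and the data cannot be perturbed freely without violating the field equations. Here we show that the passage of time removes the singularities, with no perturbation at all.

Let $M$ be a compact connected oriented $n$-manifold with $\partial M=\partial_-M\sqcup\partial_+M$, where $\partial_-M$ may be empty and $\partial_+M$ is not. A \textit{spacetime band} is a smooth Lorentzian manifold
\begin{equation}
\left(M\times I,\ -N^2dt^2+g_t\right),\qquad I\subset\R\text{ an interval},
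\end{equation}
such that in each slice $M_t$, with $k_t=\frac1{2N}\partial_tg_t$, we have $\theta^+>0$ on $\partial_+M$ for the normal pointing out of $M$, and $\theta^+<0$ on $\partial_-M$ for the normal pointing into $M$. Locally in time, any spacelike foliation with such barriers can be put in this form by following its normal lines. The \textit{null energy condition} states that $\Ric(l,l)\geq0$ for all null vectors $l$.

A \textit{region} is a set $K\subset M$ which is the closure of its interior, contains a neighborhood of $\partial_-M$, and misses $\partial_+M$. We write $\partial K$ for its boundary relative to $M$, oriented by the outward normal, and say that $\partial K$ \textit{encloses} the subsets of $K$. If $\partial K\neq\emptyset$ is smooth with $\theta^+\leq0$, it is a \textit{weakly outer trapped surface}. We call $\partial K\neq\emptyset$ an \textit{almost minimizing MOTS} if $\theta^+=0$ on its regular part and, for some constant $\Gamma$, the perimeter $P$ in the interior $\mathring M$ satisfies
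\begin{equation}\label{almin}
P(K)\leq P(F)+\Gamma|K\triangle F|\qquad\text{whenever }K\triangle F\Subset\mathring M.
\end{equation}
A smooth MOTS is \textit{stable} if on each component the linearization of $\theta^+$ has nonnegative principal eigenvalue \cite{AMS}. Finally, for $n\geq8$ set
\begin{equation}
\kappa_n=\tfrac12\left(n-3-\sqrt{(n-3)^2-4(n-2)}\right)>1.
\end{equation}

\begin{theorem}\label{T:main}
Let $8\leq n\leq10$, and consider a spacetime band satisfying the null energy condition. There is a set of times $Z\subset I$, countable if $n=8$, with Hausdorff dimension
\begin{equation}
\dim Z\leq\frac{n-8}{1+\kappa_n}<1
\end{equation}
and the following property. If $\partial K\subset M_s$ is a weakly outer trapped surface or an almost minimizing MOTS, then for every $t\in I\setminus Z$ with $t\geq s$, the slice $M_t$ contains a smooth closed embedded stable MOTS enclosing $J^+(K)\cap M_t$.
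\end{theorem}

Here $J^+$ is the causal future. The bound on $\dim Z$ is less than $0.39$ for $n=9$ and less than $0.83$ for $n=10$. The theorem covers vacuum spacetimes, and reaches the spacetime dimensions ten and eleven of string theory and supergravity. In the remaining dimensions we improve the bound $n-8$ on the singular set.

\begin{theorem}\label{T:high}
Let $n\geq11$, and consider a spacetime band satisfying the null energy condition. There is a set $Z\subset I$ of measure zero such that, for $K$ as in Theorem \ref{T:main} and $t\in I\setminus Z$ with $t\geq s$, the set $J^+(K)\cap M_t$ is enclosed by an almost minimizing MOTS $\Sigma\subset M_t$ with $\dim\sing\Sigma\leq n-9-\kappa_n$.
\end{theorem}

The proofs require horizons $\Sigma_t$ that are both nested in time and uniformly almost minimizing. Outermost horizons are nested when $n=3$ by Andersson-Mars-Metzger-Simon \cite{AMMS}, but there is no uniform bound in \eqref{almin} for inward variations of an outermost horizon. Horizons obtained from Jang's equation satisfy \eqref{almin}, but need not be nested. Our main device is to take the largest trapped region which obeys the trace inequality
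\begin{equation}\label{trace}
\int_{\partial K}f\,d\cH\leq\int_K\left(|\nabla f|+\Gamma f\right)dV\qquad\text{for all smooth }f\geq0.
\end{equation}
We show that \eqref{trace} is preserved, \textit{with the same constant}, both by Jang's equation and by passing to the causal future. The resulting horizons move outward at least at the speed of light. This permits us to adapt the dimension count of \cite{CMS1,CMS2}, which rests on the decay of positive Jacobi fields on cones due to Simon \cite{Si08} and Wang \cite{Wa}.

We now turn to the existence of black holes. The energy and momentum densities of an initial data set are $\mu=\frac12(R+(\Tr k)^2-|k|^2)$ and $J=\dv(k-(\Tr k)g)$, and its boundary is \textit{untrapped} if $H>|\Tr_{\partial M}k|$. The \textit{Urysohn width} $\mathrm{UW}_{d}(A)$ of a compact set $A\subset M$ is the infimum of those $w$ for which $A$ has a continuous map to a $d$-dimensional simplicial complex with fibers of diameter at most $w$.

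\begin{theorem}\label{T:bh}
For each $n\geq3$ there is a constant $C_n$ with the following property. Let $(M^n,g,k)$ be a compact initial data set with nonempty untrapped boundary, and suppose that $\mu-|J|\geq\Lambda>0$ on an open set $\Omega\subset\mathring M$. Assume one of the following.
\begin{enumerate}
\item[(a)] The set $\Omega_\Lambda=\{x\mid\dist(x,M\setminus\Omega)\geq14/\sqrt\Lambda\}$ has $\mathrm{UW}_{n-2}(\Omega_\Lambda)>C_n/\sqrt\Lambda$.
\item[(b)] $\Omega$ contains an $n$-cube whose opposite faces are at distances $\ell_i$, with $\frac{2n\pi^2}{n+1}\sum_i\ell_i^{-2}<\Lambda$.
\end{enumerate}
Then $(M,g,k)$ or $(M,g,-k)$ contains an almost minimizing MOTS.
\end{theorem}

Condition (b) is the cubical criterion of \cite{HKKZ} with strict inequality, now in every dimension. Condition (a) is new. It requires no cube or band, and by Lebesgue's covering lemma it holds as soon as $\Omega_\Lambda$ contains an $(n-1)$-dimensional cube with distant opposite faces. Its proof localizes the spectral width theorems in the recent preprints \cite{OA1,OA2}, which are used nowhere else. Together our results give smooth horizons of restricted topology.

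\begin{corollary}\label{C:bh}
Let $3\leq n\leq10$. Consider a spacetime band satisfying the dominant energy condition, with $\partial_-M=\emptyset$ and $\partial M$ untrapped at all times. Suppose that $M_0$ satisfies the hypotheses of Theorem \ref{T:bh}. Then, after possibly reversing time, almost every slice $M_t$ with $t>0$ contains a smooth stable MOTS. Each of its components on which $\mu>|J|$ somewhere admits a metric of positive scalar curvature.
\end{corollary}

Two questions remain open. We do not obtain smoothness for $n\geq11$. Nor do we prove that the outermost horizon is smooth: for $t\notin Z$, our proof only shows that the trapped region of $M_t$ is an increasing union of regions bounded by smooth stable MOTS.

The horizons are constructed in Section \ref{sec2}, and their evolution is studied in Section \ref{sec3}. Theorems \ref{T:main} and \ref{T:high} are proved in Section \ref{sec4}, and Theorem \ref{T:bh} and its corollary in Section \ref{sec5}. An appendix collects the facts we need about Jang's equation.

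\section{The Construction of Horizons}\label{sec2}

In this section $(M,g,k)$ is one initial data set, satisfying the boundary conditions of a spacetime band. We extend the data to a closed manifold $\hat M\supset M$. All constants can be chosen uniformly when the data range over the slices in a compact interval of time.

\subsection{Background}
A set satisfying \eqref{almin} is called \textit{$\Gamma$-minimizing}, and is always represented by the closure of its interior. We use the following standard facts, see \cite[Part III]{Ma} and \cite[Appendix A]{E1}.
\begin{enumerate}
\item[(M1)] The boundary $\Sigma$ is $C^{1,\alpha}$ outside a closed set $\sing\Sigma$ of dimension at most $n-8$. A point where $\Sigma$ is touched by a ball from either side is regular.
\item[(M2)] The ratio $\Theta(x,r)=e^{Cr}\cH(\Sigma\cap B_r(x))/(\omega_{n-1}r^{n-1})$ is nondecreasing for $r\leq r_0$. Its limit $\Theta(x)$ as $r\to0$ is at least $1+\varepsilon_n$ at singular points.
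\item[(M3)] A sequence of $\Gamma$-minimizing sets, for smoothly converging metrics, subconverges in $L^1_{loc}$ to a $\Gamma$-minimizing set. The boundaries converge as measures and in Hausdorff distance, and as single $C^{1,\alpha}$ graphs near regular points of the limit. If they satisfy equations $\theta^+=h$ with smoothly converging data, then Schauder theory makes the latter convergence smooth.
\end{enumerate}

\subsection{Trapped sets}
If $d\varphi\neq0$, let $\theta_\varphi$ be the null expansion of the level sets of $\varphi$ in the direction $\nabla\varphi$. A closed set $K\subset M$ containing a neighborhood of $\partial_-M$ is \textit{$\delta$-trapped} if $\theta_\varphi(x)\leq\delta$ whenever $\varphi|_K$ has a local maximum at $x\in K\setminus\partial_-M$, where $\varphi$ is smooth near $x$ and $d\varphi(x)\neq0$. When $\delta=0$ we say \textit{trapped}. Weakly outer trapped surfaces bound trapped sets, and by (M1) so do almost minimizing MOTS.

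The closure of any union of $\delta$-trapped sets is $\delta$-trapped. Indeed, subtracting a quartic makes the maximum of $\varphi$ strict, and it is then a limit of local maxima on members of the union. Next let $\rho$ be the signed distance to $\partial_+M$, positive outside $M$. Fix $a,\delta_0>0$ such that $\theta_\rho>\delta_0$ on the collar $\{|\rho|\leq2a\}$. Testing with $\rho$ shows that $\delta_0$-trapped sets miss this collar. We also take $a$ so small that the collar $\mathcal C=\{x\in M\mid\dist(x,\partial_-M)\leq a\}$ is smooth and trapped.

Write $\cN_r(K)$ for the closed $r$-neighborhood of $K$. Part (i) of the next lemma is a weak form of the monotonicity in \cite{AMMS}.

\begin{lemma}\label{L:prop}
(i) In a spacetime band satisfying the null energy condition, let $K\subset M_t$ be trapped. If $t'-t>0$ is small, independently of $K$, then $K'=J^+(K)\cap M_{t'}$ is trapped.

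(ii) If $K$ is $\delta$-trapped with $\delta\leq\delta_0$, then $\cN_r(K)$ is $(\delta+C_1r)$-trapped for small $r$, where $C_1$ depends only on the data.
\end{lemma}

\begin{proof}
(i) Let $\varphi|_{K'}$ have a local maximum at $x'$, with $d\varphi(x')\neq0$. For $\varepsilon>0$ let $S_\varepsilon$ be a small piece of the level set of $\varphi-\varepsilon\dist(\cdot,x')^2$ through $x'$. It contains no interior point of $K'$, and so it misses the chronological future $I^+(K)$. Take a causal curve $\gamma$ from some $x\in K$ to $x'$. It avoids $I^+(K)$, and in particular stays away from $\partial M$. By \cite[Theorem 10.51]{ON}, $\gamma$ is a null geodesic normal to $S_\varepsilon$, with no focal points of $S_\varepsilon$ strictly between $x'$ and $x$. It is the outward null normal, since $K'$ contains the futures of the points of $\gamma$.

As $\gamma$ is short it has no conjugate points. The determinant that detects whether $x$ is focal is therefore a nonzero polynomial in $\varepsilon$, and we take $\varepsilon$ not to be a root. The null geodesics normal to $S_\varepsilon$ near $\gamma$ then form a smooth null hypersurface, which meets $M_t$ in a hypersurface $S$ through $x$. Points of $M_t$ just outside $S$ lie in $I^-(S_\varepsilon)$, and hence not in $K$. Thus $\theta^+\leq0$ for $S$ at $x$. By the Raychaudhuri equation the same holds for $S_\varepsilon$ at $x'$. Now let $\varepsilon\to0$.

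(ii) Apply the same argument to the metric $-dt^2+g$, in which the future of $K$ at time $r$ is $\cN_r(K)$. The sections of the null hypersurface are now equidistant hypersurfaces in $(M,g)$. Along $\gamma$ we have $H'=-|\II|^2-\Ric(\nu,\nu)\leq C$, and the derivative of $\Tr k-k(\nu,\nu)$ is bounded because $\nu$ is parallel.
\end{proof}

\subsection{Admissible regions}
Given $\Gamma>0$, a region $K$ is \textit{admissible} if it is trapped and
\begin{equation}\label{inner}
P(K\cup G)\leq P(G)+\Gamma|K\setminus G|\qquad\text{for every }G\subset M\text{ of finite perimeter}.
\end{equation}
In other words, adjoining $K$ to a set never increases $P-\Gamma|\cdot|$.

\begin{lemma}\label{L:trace}
For a closed set $K$, inequality \eqref{trace} implies \eqref{inner}. The converse holds if $\partial K$ is $C^1$ outside a closed $\cH$-null set.
\end{lemma}

\begin{proof}
By the coarea formula, \eqref{trace} is equivalent to the statement that for every smooth $\psi$ and almost every $c$,
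\[
\cH(\partial K\cap\{\psi\leq c\})\leq\cH(K\cap\{\psi=c\})+\Gamma|K\cap\{\psi\leq c\}|.
\]
For $G=\{\psi>c\}$ we have $P(K\cup G)\leq\cH(\partial K\cap\{\psi\leq c\})+\cH(\{\psi=c\}\setminus K)$, with equality for almost every $c$ under the regularity assumption. This proves the converse, and also \eqref{inner} for such $G$. A general $G$ is an $L^1$ limit of such sets with converging perimeters, and $P$ is lower semicontinuous.
\end{proof}

A smooth region satisfies \eqref{trace} for large $\Gamma$, by the divergence theorem applied to an extension of its unit normal. A region satisfying \eqref{almin} also satisfies \eqref{inner} for large $\Gamma$: first adjoin a thin collar of $\partial_-M$ to $G$, and then use
\begin{equation}\label{submod}
P(K\cup G)+P(K\cap G)\leq P(K)+P(G).
\end{equation}
Let $C_0=n\sup_{\hat M}|k|$. From now on we assume that $\Gamma\geq C_0+1$ and that $\mathcal C$ is admissible.

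\begin{lemma}\label{L:max}
Inequality \eqref{inner} passes from a family of regions to the closure of their union. In particular there is a largest admissible region, possibly empty.
\end{lemma}

\begin{proof}
It suffices to treat a countable family. The inequality passes to finite unions by iteration, and to the full union $U$ by lower semicontinuity. For a member $K$ and $x\in K$, the choice $G=M\setminus B_r(x)$ gives $P(K;B_r)\leq\cH(K\cap\partial B_r)+\Gamma|K\cap B_r|$ for almost every $r$. The isoperimetric inequality then yields $|K\cap B_r(x)|\geq cr^n$ for small $r$, uniformly over the family. The same bound holds for $U$ at each point of $\overline U$, so $|\overline U\setminus U|=0$ by the Lebesgue density theorem.
\end{proof}

\begin{proposition}\label{P:horizon}
If the largest admissible region $K$ is nonempty, then $\partial K$ is an almost minimizing MOTS. The constant in \eqref{almin} depends only on $\Gamma$ and the data. If $\partial K$ is smooth, then it is stable.
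\end{proposition}

\begin{proof}
We use the limit of the regularized Jang equation; compare \cite{SY81,E1,Zha}. Let $C_r$ be the constant of Proposition \ref{P:jang} for $r=a/4$, and fix $h_0>\max\{\Gamma+C_0,C_r\}+1$. For small $s>0$ choose a smooth function $h$ on $\hat M$, with $|h|\leq h_0$, such that
\begin{itemize}
\item $h=h_0$ on $K$ and within distance $a$ of $\partial_-M$;
\item $h\geq0$ on $M$, and $h=0$ on $M\setminus\cN_s(K)$;
\item $h\leq0$ on $\{0\leq\rho\leq2a\}$, and $h=-h_0$ on $\{a\leq\rho\leq2a\}$.
\end{itemize}
For $\tau>0$ solve $\theta[u_\tau]=h-\tau u_\tau$ by Proposition \ref{P:jang}, with $f=0$, and set $w_\tau=\tau u_\tau$. The maximum principle gives $|w_\tau|\leq h_0+C_0$, and \eqref{grad} bounds $|\nabla w_\tau|$ independently of $\tau$. The vector field $X_\tau=-\nabla u_\tau/\sqrt{1+|\nabla u_\tau|^2}$ satisfies $|\dv X_\tau-h+w_\tau|\leq C_0$. Along a sequence $\tau\to0$ we have $w_\tau\to w$ uniformly and $X_\tau\to X$ weakly, where
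\begin{equation}\label{divX}
|X|\leq1,\qquad|\dv X-h+w|\leq C_0.
\end{equation}

Observe that $\int w_\tau\dv X_\tau\geq\int|\nabla w_\tau|-\tau|\hat M|$, and so $\int|\nabla w|\leq\int w\dv X$. On the other hand $\int_F\dv X\leq P(F)$ for every $F\subset\hat M$. By the coarea formula, for almost every $c$ the set $E_c=\{w>c\}$ has $P(E_c)=\int_{E_c}\dv X$. Therefore
\begin{equation}\label{calib}
P(E_c)-\int_{E_c}\dv X\leq P(F)-\int_F\dv X\qquad\text{for all }F\subset\hat M.
\end{equation}
We consider only such $c$, and require also that $|\{w=c\}|=0$. Then $E_c$ is $\Gamma_1$-minimizing with $\Gamma_1=2h_0+2C_0$. The subgraphs $\{z<u_\tau-c/\tau\}\subset\hat M\times\R$ are $\Gamma_1$-minimizing too, since the vertically invariant extension of their normal has divergence $\dv X_\tau$. They converge to $E_c\times\R$, and their boundaries have expansion $h-c-\tau z$. By (M3), $\theta^+=h-c$ on the regular part of $\partial E_c$.

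Next we locate these sets. Proposition \ref{P:jang}(i) shows that $w\geq1$ near $\partial_-M$ and $w\leq-1$ near $\{\rho=3a/2\}$. For $c<1$, we may combine \eqref{calib} and \eqref{inner} to find
\[
\int_{K\setminus E_c}\dv X\leq P(K\cup E_c)-P(E_c)\leq\Gamma|K\setminus E_c|.
\]
By \eqref{divX} the integrand exceeds $\Gamma$. Thus $|K\setminus E_c|=0$, and $w\geq1$ on $K$.

Choose $\delta\in(C_1s,2C_1s)$ so that $-\delta$ is one of the levels above. Let $E$ be the part of $\overline{E_{-\delta}}$ lying in $M\cup\{0\leq\rho\leq3a/2\}$. On $\{|\rho|\leq 3a/2\}$ we have $h+\delta<\delta_0$, so testing with $\rho$ shows that $E\subset M$ misses $\{|\rho|\leq a\}$. Since $w\geq1$ on $K$, the number $r=\dist(K,\partial E)$ is positive. A point $y\in\partial E$ realizing this distance is regular by (M1), and $\cN_r(K)\subset E$ touches $\partial E$ there. If $r\leq s$, then Lemma \ref{L:prop}(ii) gives $\delta\leq h(y)+\delta\leq C_1s$, a contradiction. Hence $h=0$ along $\partial E$, and $\theta^+=\delta$ on its regular part.

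Now let $G$ have finite perimeter, and put $G'=G\cup K$. From \eqref{submod}, \eqref{calib} and \eqref{divX},
\[
P(E\cup G')-P(G')\leq\int_{E\setminus G'}\dv X\leq\Gamma|E\setminus G'|+h_0|\cN_s(K)\setminus K|.
\]
Adding \eqref{inner} shows that $E$ satisfies \eqref{inner} up to the error $h_0|\cN_s(K)\setminus K|$, which tends to zero with $s$. The constant $\Gamma_1$ does not depend on $s$. By (M3), the sets $E$ therefore subconverge as $s\to0$ to a region which contains $K$, satisfies \eqref{inner}, and is bounded by a $\Gamma_1$-minimizing MOTS. This region is admissible, so it equals $K$.

Finally, suppose that $\partial K$ is smooth with an unstable component. Pushing this component outward by the principal eigenfunction foliates a thin layer by hypersurfaces with $\theta^+<0$, and hence with $H\leq C_0<\Gamma$. The divergence theorem for their unit normal extends \eqref{trace} from $K$ to the union of $K$ with the layer. This union is admissible, contrary to maximality.
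\end{proof}

\section{The Evolution of Horizons}\label{sec3}

Consider a spacetime band satisfying the null energy condition, with $I$ compact. Choose $b>0$ so that for all $s\leq t'$ in $I$ and all covectors $\xi$,
\begin{equation}\label{metric}
e^{-b(t'-s)}dV_s\leq dV_{t'},\qquad e^{-b(t'-s)}|\xi|_{g_s}dV_s\leq|\xi|_{g_{t'}}dV_{t'}.
\end{equation}
Fix $\Gamma\geq b/\min N$, large enough for Section \ref{sec2} to apply at all times. Let $K_t$ be the largest admissible region in $M_t$, viewed as a subset of $M$, and set $\Sigma_t=\partial K_t$.

\begin{proposition}\label{P:nested}
If $t<t'$, then $J^+(K_t)\cap M_{t'}\subset K_{t'}$. Consequently $K_t\subset K_{t'}$, and in a fixed background metric
\begin{equation}\label{speed}
\dist(\Sigma_t,\Sigma_{t'})\geq c\,|t'-t|
\end{equation}
for some constant $c>0$.
\end{proposition}

\begin{proof}
By iteration we may assume that $t'-t$ is small. Write $K=K_t$ and $K'=J^+(K)\cap M_{t'}$. The region $K'$ is trapped by Lemma \ref{L:prop}(i). In view of Lemma \ref{L:trace} and the maximality of $K_{t'}$, it remains to prove \eqref{trace} for $K'$.

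For $y\in\reg\Sigma_t$, let $\Phi_s(y)\in M$ be the position at time $s$ of the outward null geodesic normal to $\Sigma_t$ at $y$. Let $Y$ be the set of those $y$ whose geodesic avoids $I^+(K)$ up to time $t'$. A point $x'\in\partial K'$ is joined to some $y\in K$ by a null geodesic. The smooth domain $I^-(x')\cap M_t$ touches $K$ from the outside at $y$, so $y$ is regular by (M1) and the geodesic is the outward normal one. Hence $\partial K'\subset\Phi_{t'}(Y)$.

Let $a_s(y)$ be the Jacobian of $\Phi_s\colon(\reg\Sigma_t,g_t)\to(M,g_s)$. For $y\in Y$ there are no focal points before time $t'$, and the expansion vanishes initially. The Raychaudhuri equation then gives
\begin{equation}\label{area}
a_{t'}(y)\leq a_s(y)\leq1,\qquad t\leq s\leq t'.
\end{equation}
The map $(y,s)\mapsto\Phi_s(y)$ takes $Y\times(t,t')$ into $K'\setminus K$, and it is injective. Indeed, if two of the geodesics visit the same point of $M$ at different times, then the later visit lies in $I^+(K)$. If they visit it at the same time, then both enter $I^+(K)$ afterwards. Moreover $\partial_s\Phi_s$ is normal to the wave front and has $g_s$-length $N$, so the Jacobian of this map with respect to $g_s$ is $Na_s$.

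For smooth $f\geq0$, differentiating $e^{-b(t'-s)}f(\Phi_s(y))$ in $s$ gives
\[
f(\Phi_{t'}(y))\leq e^{-b(t'-t)}f(y)+\int_t^{t'}e^{-b(t'-s)}\left(N|df|_{g_s}+bf\right)(\Phi_s(y))\,ds.
\]
Multiply by $a_{t'}(y)$, use \eqref{area}, and integrate over $Y$. The area formula and \eqref{metric} produce
\[
\int_{\partial K'}f\,d\cH_{t'}\leq e^{-b(t'-t)}\int_{\Sigma_t}f\,d\cH_t+\int_{K'\setminus K}\left(|df|_{g_{t'}}+\Gamma f\right)dV_{t'}.
\]
By Proposition \ref{P:horizon} and Lemma \ref{L:trace}, $K$ satisfies \eqref{trace} at time $t$. With \eqref{metric}, this bounds the first term on the right by $\int_K(|df|_{g_{t'}}+\Gamma f)dV_{t'}$. Thus $K'$ satisfies \eqref{trace} with the same constant $\Gamma$.

The last assertions follow because curves in $M$ of sufficiently small speed $c$ are causal.
\end{proof}

\section{The Singular Times}\label{sec4}

We keep the setting of Section \ref{sec3}, with $n\geq8$. The horizons $\Sigma_t$ are disjoint, so there is a well defined time function $T$ on the set
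\[
S=\bigcup_{t\in I}\sing\Sigma_t\subset M.
\]
Following the strategy of \cite{CMS1,CMS2}, we bound the dimension of $S$ and show that $T$ is H\"older continuous on $S$ with an exponent greater than two. Inequality \eqref{speed} is what allows us to ignore the dependence of the equation on time.

\subsection{Background}
We use three facts about perimeter minimizing sets in $\R^n$.
\begin{enumerate}
\item[(E1)] The regular part of the boundary is connected. If two such sets are nested and their boundaries meet, then they coincide \cite{BG,Si87}.
\item[(E2)] A singular minimizing cone is invariant under translations by a subspace of dimension at most $n-8$ only, its \textit{spine} \cite[Chapter 28]{Ma}.
\item[(E3)] On the regular part of the link of a singular minimizing cone, the infimum of the Dirichlet eigenvalues of $-\Delta-|\II|^2$ over compact domains is at most $-(n-2)$ \cite{Zhu}.
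\end{enumerate}
The following decay estimate is known \cite{Si08,Wa}; we include the short proof.

\begin{lemma}\label{L:decay}
Let $\mathbf C$ be a singular minimizing cone, let $Q\subset\reg\partial\mathbf C$ be compact, and let $0<\gamma<\kappa_n$. There is a constant $C$ such that every positive Jacobi field $u$ on $\reg\partial\mathbf C$ satisfies
\[
\sup_{LQ}u\leq CL^{-\gamma}\inf_Qu\qquad\text{for all }L\geq1.
\]
\end{lemma}

\begin{proof}
The number $\kappa_n$ is the smaller root of $\gamma(n-3-\gamma)=n-2$. By (E3) there is a compact smooth domain $D$ in the regular part of the link whose first Dirichlet eigenvalue is below $-\gamma(n-3-\gamma)$. Let $\psi\geq0$ be the eigenfunction, and set $V(r)=\int_Du(r\vartheta)\psi(\vartheta)d\vartheta$. In Green's formula the boundary term has a sign, and we obtain
\[
r^2V''+(n-2)rV'+\gamma(n-3-\gamma)V\leq0.
\]
Thus $y(s)=e^{\gamma s}V(e^s)$ satisfies $y''+(n-3-2\gamma)y'\leq0$, where $n-3-2\gamma>0$. If $y'$ were positive somewhere, then $y$ would tend to $-\infty$ as $s\to-\infty$. Hence $V(L)\leq L^{-\gamma}V(1)$. Now apply the Harnack inequality on a compact connected set containing $Q\cup D$, and on its dilate by $L$.
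\end{proof}

Let $\Theta_t$ be the ratio in (M2) for $\Sigma_t$. For $\eta>0$ and $0<\varrho\leq r_0$ define
\[
\cS(\eta,\varrho)=\left\{x\in S\mid\Theta_{T(x)}(x,\varrho)\leq\Theta_{T(x)}(x)+\eta\right\}.
\]
For each $\eta$, countably many of these sets cover $S$. We work in finitely many coordinate charts. Suppose that $x_i\in\cS(1/i,\varrho_i)$ and $r_i\leq\varrho_i/i$, and dilate by $r_i^{-1}$ about $x_i$. After passing to a subsequence the metrics converge to a Euclidean one. By (M2) and (M3), the regions $K_{T(x_i)}$ converge to a minimizing set whose area ratios about the origin are constant and greater than one. The limit is therefore a singular cone $\mathbf C$. If $\Sigma_{t_i}$ passes within distance $O(r_i)$ of $x_i$, then $t_i-T(x_i)\to0$ by \eqref{speed}. In that case $K_{t_i}$ subconverges to a set which minimizes for the same Euclidean metric, and which contains or is contained in $\mathbf C$.

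\subsection{The dimension of $S$}

\begin{proposition}\label{P:dim}
We have $\dim S\leq n-8$. If $n=8$, then $S$ is countable.
\end{proposition}

\begin{proof}
We claim that for each $\varepsilon>0$ there is $\eta>0$ with this property: if $x\in\cS(\eta,\varrho)$ and $r\leq\eta\varrho$, then $\cS(\eta,\varrho)\cap B_r(x)$ lies within distance $\varepsilon r$ of an $(n-8)$-plane through $x$. Iterated covering then gives $\dim\cS(\eta,\varrho)\leq n-8+o(1)$ as $\varepsilon\to0$. For $n=8$ the points of $\cS(\eta,\varrho)$ are isolated. So the claim implies the proposition.

If the claim fails, blow up along a sequence of counterexamples to obtain a cone $\mathbf C$. By (E2) there are points $x_i'\in\cS(1/i,\varrho_i)$ which converge after rescaling to a point $v$ outside the spine of $\mathbf C$. The regions $K_{T(x_i')}$ converge to $v+\mathbf C'$ for a second singular cone $\mathbf C'$, and the sets $\mathbf C$ and $v+\mathbf C'$ are nested. By scaling, $\mathbf C$ and $sv+\mathbf C'$ are nested in the same order for all $s>0$. Letting $s\to0$, we find $\mathbf C'=\mathbf C$ from (E1). It follows that the Jacobi field $\langle\nu,v\rangle$ on $\partial\mathbf C$ does not change sign. It is homogeneous of degree zero, so by Lemma \ref{L:decay} it cannot have a strict sign. By the maximum principle it vanishes identically. Thus $v$ lies in the spine, a contradiction.
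\end{proof}

\subsection{The separation of horizons}

\begin{proposition}\label{P:holder}
For each $0<\lambda<\kappa_n$ there is $\eta>0$ such that, if $x\in\cS(\eta,\varrho)$, $x'\in\Sigma_{t'}$ and $|x-x'|\leq\eta^2\varrho$, then
\[
|T(x)-t'|\leq C(\lambda,\varrho)\,|x-x'|^{1+\lambda}.
\]
\end{proposition}

\begin{proof}
Let $t=T(x)\neq t'$. Define $m(r)$ to be the least $d$ such that $\dist(\cdot,\Sigma_{t'})\leq d$ on at least half of $\Sigma_t\cap B_r(x)$, measured by area. We claim that there are $\eta>0$ and $L_0$ such that
\begin{equation}\label{step}
\frac{|x-x'|}{\eta}\leq r\leq\eta\varrho\quad\Longrightarrow\quad m(Lr)\leq L^{-\lambda}m(r)\ \text{ for some }L\in[2,L_0].
\end{equation}
Granting this, start from $r=|x-x'|/\eta$, where $m(r)\leq Cr$, and apply \eqref{step} until reaching a radius $\bar r>\eta\varrho$. Then $m(\bar r)\leq Cr(r/\eta\varrho)^\lambda$. Since $m(\bar r)\geq c|t-t'|$ by \eqref{speed}, the proposition follows.

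Suppose that \eqref{step} fails for $\eta=1/i$ and $L_0=i$, and blow up at the corresponding scales $r_i$. The regions $K_{t_i}$ converge to a singular cone $\mathbf C$. The limit of $K_{t_i'}$ is nested with $\mathbf C$ and has the origin on its boundary, so it equals $\mathbf C$ by (E1). By (M3), near any compact subset of $\reg\partial\mathbf C$ the rescaled $\Sigma_{t_i'}$ is a normal graph over the rescaled $\Sigma_{t_i}$, and the graph function tends smoothly to zero. Let $u_i$ be its absolute value. According to \eqref{speed},
\[
u_i\geq c\,|t_i-t_i'|/r_i.
\]
Both hypersurfaces are MOTS, for rescaled data which differ by $O(|t_i-t_i'|)$ in every $C^l$ norm. Subtracting the two equations gives
\[
\mathcal L_iu_i=O(|t_i-t_i'|)=O(r_i)\,u_i,
\]
where the linear operators $\mathcal L_i$ converge locally smoothly to the Jacobi operator of $\partial\mathbf C$. By (E1) and the Harnack inequality there are constants $c_i>0$ such that $u_i/c_i$ subconverges to a positive Jacobi field $u$ on $\reg\partial\mathbf C$.

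Choose a compact set $Q\subset\reg\partial\mathbf C\cap B_1$ carrying more than half the area of $\partial\mathbf C\cap B_1$. On compact parts of the regular set, the rescaled distance to $\Sigma_{t_i'}$ is $(1+o(1))u_i$. Since area measures converge, for each fixed $L$ we have
\[
\limsup_{i\to\infty}\frac{m(Lr_i)}{c_ir_i}\leq\sup_{LQ}u,\qquad\liminf_{i\to\infty}\frac{m(r_i)}{c_ir_i}\geq\inf_Qu.
\]
Lemma \ref{L:decay}, with $\lambda<\gamma<\kappa_n$ and $L$ large, now yields $m(Lr_i)<L^{-\lambda}m(r_i)$ for large $i$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{T:main} and \ref{T:high}}
First keep $I$ and $\Gamma$ fixed. Let $d>n-8$ and $0<\lambda<\kappa_n$. By Propositions \ref{P:dim} and \ref{P:holder}, $S$ is a countable union of sets $S'$ with the following property. For every $\varepsilon>0$, $S'$ is covered by subsets $S_j$, of diameter at most $r_j<\varepsilon$, such that $\sum r_j^d<\varepsilon$ and each $T(S_j)$ lies in an interval $I_j$ of length $Cr_j^{1+\lambda}$. Here $C$ depends on $S'$ but not on $\varepsilon$.

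It follows that $\dim T(S)\leq d/(1+\lambda)$, and so $\dim T(S)\leq(n-8)/(1+\kappa_n)$. When $n=8$, $T(S)$ is countable. For $t\notin T(S)$ the horizon $\Sigma_t$ is smooth, and it is stable by Proposition \ref{P:horizon}. If $n\geq11$, take also $d>1+\lambda$. Then
\[
\int_I\sum_{\{j\,\mid\,t\in I_j\}}r_j^{d-1-\lambda}\,dt\leq C\varepsilon.
\]
Fatou's lemma shows that $\mathcal H^{d-1-\lambda}(S'\cap\Sigma_t)=0$ for almost every $t$. Letting $d\downarrow n-8$ and $\lambda\uparrow\kappa_n$ along sequences, we obtain $\dim\sing\Sigma_t\leq n-9-\kappa_n$ for almost every $t$.

Now exhaust the original time interval by countably many compact intervals. Let $Z$ be the union of the exceptional sets just found, over all these intervals and all large integers $\Gamma$. Given $K\subset M_s$ as in the theorems and $t\geq s$, choose one of the intervals containing $s$ and $t$, and choose $\Gamma$ so large that $K$ is admissible. Then $K\subset K_s$, and by Proposition \ref{P:nested} the horizon $\Sigma_t$ encloses $J^+(K)\cap M_t$. If $t\notin Z$, it has the stated regularity. \qed

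\section{Black Hole Existence}\label{sec5}

\subsection{Proof of Theorem \ref{T:bh}: the spectral inequality}
Here $\partial_-M=\emptyset$. Assume that neither $k$ nor $-k$ admits an almost minimizing MOTS. Choose a smooth function $\beta\geq0$ on $\hat M$ with $\{\beta=0\}=M$, and use Proposition \ref{P:jang} with $f=0$ to solve
\[
\theta[u_\tau]=-(\tau+\beta)u_\tau.
\]
The functions $w_\tau=\tau u_\tau$ are uniformly bounded. We claim that they tend to zero uniformly as $\tau\to0$.

If not, then after possibly replacing $(k,u_\tau)$ with $(-k,-u_\tau)$, we have $\max w_\tau\to c>0$ along a sequence. Let $w^*(x)=\limsup_{\tau\to0,\,y\to x}w_\tau(y)$ along this sequence, and let $K=\{w^*=c\}$. This set is compact and nonempty. It lies in $M$, since Proposition \ref{P:jang}(i) bounds $u_\tau$ locally where $\beta>0$. Suppose that $\varphi|_K$ has a strict local maximum at $x$, with $d\varphi(x)\neq0$. For small $\varepsilon>0$, the function $w^*+\varepsilon\varphi$ attains its maximum over a fixed small ball at an interior point. Along a subsequence, maximum points $x_\tau$ of $w_\tau+\varepsilon\varphi$ converge to such a point $x_\varepsilon$, with $w_\tau(x_\tau)\to w^*(x_\varepsilon)$. At $x_\tau$, ellipticity gives
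\[
\theta[-\varepsilon\varphi/\tau]\leq\theta[u_\tau]\leq-w_\tau.
\]
The left side converges to $\theta_\varphi(x_\varepsilon)$. As $\varepsilon\to0$ we have $x_\varepsilon\to x$ and $w^*(x_\varepsilon)\to c$, so $K$ is $(-c)$-trapped. By Lemma \ref{L:prop}(ii), $\cN_r(K)$ is trapped for small $r$. It is a union of balls of radius $r$, so by Lemma \ref{L:max} it is admissible for large $\Gamma$. Proposition \ref{P:horizon} then produces an almost minimizing MOTS. This contradiction proves the claim.

Let $\bar g=g+du_\tau^2$ be the metric of the graph, with scalar curvature $\bar R$. Over $\mathring M$ the right side of \eqref{jacobi} is nonnegative. The left side is the linearized null expansion, which can be written \cite{S81,AEM} as $\omega\,(\dv Y-|Y|^2+q)$. Here $Y=k(\nu,\cdot)^\top-\nabla\log\omega$, and
\[
q=\tfrac12\bar R-\mu-J(\nu)-\tfrac12|\II+k|_{\bar g}^2-\tfrac12w_\tau^2-w_\tau\Tr_gk.
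\]
Multiplying $\dv Y-|Y|^2+q\geq0$ by $\psi^2$ and integrating by parts gives
\begin{equation}\label{spectral}
\int\left(|\nabla\psi|^2+\tfrac12\bar R\psi^2\right)dV_{\bar g}\geq(\Lambda-o(1))\int\psi^2dV_{\bar g},\qquad\psi\in C_c^\infty(\Omega),
\end{equation}
as $\tau\to0$. The spectral cube inequality \cite[Theorem 1.4]{HKKZ}, valid for all $n$, states that a cube on which the first Dirichlet eigenvalue of $-\Delta+\frac12R$ is $\Lambda'>0$ has $\sum\ell_i^{-2}\geq\frac{(n+1)\Lambda'}{2\pi^2n}$. Since $\bar g\geq g$, this contradicts (b).

\subsection{Proof of Theorem \ref{T:bh}: the Urysohn width}
We use the following result, proved in \cite{OA1} for $n\geq4$ and in \cite{OA2} for $n=3$. There is a constant $c_n$ such that every complete connected $n$-manifold without boundary, on which $-4\Delta+R\geq\lambda>0$ as quadratic forms, has a continuous map to a simplicial complex of dimension at most $n-2$ with fibers of diameter at most $c_n/\sqrt\lambda$. To apply it we construct a complete graph over a neighborhood of $\Omega_\Lambda$.

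Fix $\tau$ so small that \eqref{spectral} implies $-4\Delta_{\bar g}+\bar R\geq\Lambda$ on $\Omega$, and set $\alpha=\sqrt{\Lambda/2}$. Since $3\pi/\alpha<14/\sqrt\Lambda$, there is a smooth function $\sigma\colon\hat M\to[-2,1]$ with $|\nabla\sigma|_g\leq\alpha/\pi$, equal to $-2$ near $\Omega_\Lambda$ and to $1$ outside a compact subset of $\Omega$. Take $r$ so small that $\sigma=-2$ on $\cN_r(\Omega_\Lambda)$ and the closure $\Omega'$ of $\cN_r(\{\sigma<1\})$ lies in $\Omega$. Let $e^{-f/2}$ agree near $\Omega'$ with first Dirichlet eigenfunctions of $-4\Delta_{\bar g}+\bar R$ on the components of a larger smooth domain in $\Omega$, and extend $f$ to $\hat M$. Then
\[
R_f:=\bar R+2\Delta f-|\nabla f|^2\geq\Lambda\qquad\text{on }\Omega'.
\]

Let $C_r$ be the constant of Proposition \ref{P:jang} for the data $(\bar g,0,f)$. By truncating $\alpha\tan(\pi s/2)$, we find a smooth odd function $\Pi$, with derivative bounded between positive constants, such that
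\[
\Pi(1)>C_r+1,\qquad\Pi'\leq\frac{\pi}{2\alpha}(\alpha^2+\Pi^2).
\]
For these data and each $j\geq1$, let $v_j$ solve $\theta[v_j]=p_j(x,v_j)$, where
\[
p_j(x,z)=\Pi(\sigma(x)+e^{-z})-z/j.
\]
The maximum principle gives $-\log2\leq v_j\leq j\,\Pi(3)$, so $p_j$ and $d_xp_j$ are uniformly bounded along the graphs. Proposition \ref{P:jang}(i) gives $v_j<0$ on $\Omega_\Lambda$ and $v_j\geq j$ outside $\Omega'$.

Next we show that the functions $e^{-v_j}$ are uniformly Lipschitz. On the graph of $v_j$ let $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$. Then $\Delta_fz=-p_j\omega$, and hence $\Delta_fe^{-z}\geq-Ce^{-z}$. At a minimum point of $\omega e^z$ we therefore have $\Delta_f\omega\geq-C\omega$. There, \eqref{jacobi} yields $(1-\omega^2)e^{-z}\leq C\omega$. Since $z\geq-\log2$, this bounds $\omega e^z$ from below independently of $j$, as required.

A subsequence of $e^{-v_j}$ converges uniformly to a function $\zeta\geq0$, and the open set $U=\{\zeta>0\}$ satisfies $\Omega_\Lambda\subset U\subset\Omega'$. By elliptic estimates, $v=-\log\zeta$ is a smooth solution on $U$ of $\theta[v]=p:=\Pi(\sigma+e^{-v})$. As $v\to\infty$ at $\partial U$, its graph is complete. Give the graph the weight function $\tilde f=f-\log\omega$. The Gauss equation and \eqref{jacobi} show that its weighted scalar curvature is
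\begin{align*}
R_{\tilde f}&=R_f+p^2+|\II|^2+|\nabla\log\omega|^2+2d_xp(\nu)-2\omega^{-1}(1-\omega^2)\partial_zp\\
&\geq\Lambda+\Pi^2-2\Pi'|\nabla\sigma|\geq\Lambda/2.
\end{align*}
Thus $e^{-\tilde f/2}$ is a positive supersolution of $-4\Delta+R-\Lambda/2$, and the cited theorem applies to each component of the graph. The metric of the graph dominates $g$, so $\mathrm{UW}_{n-2}(\Omega_\Lambda)\leq c_n\sqrt{2/\Lambda}$. This contradicts (a) with $C_n=\sqrt2\,c_n$. \qed

\subsection{Proof of Corollary \ref{C:bh}}
Reversing time replaces $k$ with $-k$. By Theorem \ref{T:bh} we may thus assume that $M_0$ contains an almost minimizing MOTS. The dominant energy condition implies the null energy condition, so smooth stable MOTS exist at almost all later times. This follows from Theorem \ref{T:main} when $n\geq8$, and from Propositions \ref{P:horizon} and \ref{P:nested} when $n\leq7$. On each component, stability gives \cite{GS}
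\[
\int\left(|\nabla\psi|^2+\tfrac12R_\Sigma\psi^2\right)\geq\int(\mu-|J|)\psi^2\qquad\text{for all }\psi.
\]
If $\mu>|J|$ somewhere, then $-2\Delta+R_\Sigma$ is a positive operator. Hence so is the conformal Laplacian when $n\geq4$, while for $n=3$ the component is a sphere by Gauss-Bonnet. \qed

\appendix
\section{Graphs of Prescribed Expansion}

Let $(\hat M,g)$ be closed, with a symmetric 2-tensor $k$ and a smooth function $f$, both extended trivially to $\hat M\times\R$. The graph of a function $u$ has upward unit normal $\nu$, with vertical component $\omega=(1+|\nabla u|^2)^{-1/2}$. Its weighted null expansion is
\[
\theta[u]=H-\nu(f)+\Tr k-k(\nu,\nu),\qquad H=-\dv(\omega\nabla u).
\]
The arguments below are those of \cite{SY81,E1}.

\begin{proposition}\label{P:jang}
Let $p(x,z)$ be smooth, with $\partial_zp<0$ and $p\to\mp\infty$ as $z\to\pm\infty$. Then $\theta[u]=p(x,u)$ has a smooth solution, with the following properties.

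(i) For small $r$ there is $C_r$, depending only on $r,g,k,f$, such that each ball $B_r(x)$ contains points $y_\pm$ with
\[
u(y_-)\leq u(x)\leq u(y_+),\qquad p(y_-,u(y_-))\leq C_r,\qquad p(y_+,u(y_+))\geq-C_r.
\]

(ii) With $B=(\Ric+\nabla^2f+\nabla_\nu k)(\nu,\nu)-\nabla_\nu\Tr k$, we have on the graph
\begin{equation}\label{jacobi}
-\Delta\omega+\langle\nabla f,\nabla\omega\rangle+2k(\nu,\nabla\omega)-(|\II|^2+B)\omega=\omega\,d_xp(\nu)-(1-\omega^2)\partial_zp.
\end{equation}
In particular, at a minimum point of $\omega$,
\begin{equation}\label{grad}
(1-\omega^2)|\partial_zp|\leq\left(C(g,k,f)+|d_xp|\right)\omega.
\end{equation}
\end{proposition}

\begin{proof}
For (i), let $\chi=(r^2-\dist(x,\cdot)^2)^{1/2}$. The graphs of $\pm\chi$ are geodesic hemispheres, so $|\theta[\pm\chi]|\leq C_r$. Since $\chi$ has infinite slope at $\partial B_r(x)$, the function $u-\chi$ has an interior minimum $y_-$ and $u+\chi$ has an interior maximum $y_+$. Comparing second derivatives at these points gives the bounds on $p$. The inequalities for $u$ hold because $\chi$ is largest at $x$.

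The left side of \eqref{jacobi} is the variation of $\theta$ under the normal velocity $\omega$. Vertical translation preserves $\theta$, and its velocity is $\omega\nu+\partial_z^\top$. The variation therefore equals $-\partial_z^\top(p)$, which is the right side.

For existence, use the continuity method with the data $(sk,\,sf,\,sp-(1-s)z)$, $s\in[0,1]$. The maximum principle bounds $u$, and \eqref{grad} bounds $\nabla u$. Higher estimates follow from the De Giorgi-Nash and Schauder theories. The linearization is invertible since $\partial_zp<0$.
\end{proof}

\end{document}
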